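\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\sma}{\wedge}
\newcommand{\modmod}{/\!\!/}
\newcommand{\Ub}{\overline{U}}
\newcommand{\Pic}{\mathrm{Pic}}

\title[Finite spectra which admit a $v_n^1$-self-map]{Finite spectra which admit a
$v_n^1$-self-map, at every prime and every height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bhattacharya and Egger constructed $2$-local finite spectra of type $2$ with a
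$v_2$-self-map of periodicity $1$. We show that periodicity $1$ occurs at every
prime $p$ and every height $n$. Our finite spectra have $BP$-homology free over
$BP_*/(p,v_1,\dots,v_{n-1})$, and the self-map induces multiplication by $v_n$ on
it. More generally, every invariant regular sequence in $BP_*$ is realized by finite
spectra and self-maps, up to a finite multiplicity.
\end{abstract}

\maketitle
\begin{center}Keywords: stable homotopy, $v_n$-periodicity, Smith--Toda complexes\end{center}
\tableofcontents

\section{Introduction}\label{sec:intro}

Fix a prime $p$. All spectra, including $MU$, are localized at $p$. For $n\geq 1$ the
Morava $K$-theory $K(n)$ has coefficients $\Fp[v_n^{\pm1}]$ with $|v_n|=2p^n-2$, and
we put $K(0)=H\mathbb{Q}$ and $K(\infty)=H\Fp$. A finite spectrum $X$ has type $n$ if
$n$ is the least integer with $K(n)_*X\neq0$. A map $v\colon\Sigma^tX\to X$ is a
$v_n$-self-map if it is an isomorphism on $K(n)_*X$ and nilpotent on the other Morava
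$K$-theories. We say that $v$ has \emph{periodicity} $k$, or is a
\emph{$v_n^k$-self-map}, if $K(n)_*v$ is multiplication by the scalar $v_n^k$. The
basic existence result is the periodicity theorem \cite[Theorem~9]{HS}.

\begin{thm}[Hopkins--Smith]\label{thm:HS}
Let $X$ be a finite spectrum of type $n\geq1$. For some $i\geq0$ there is a self-map
of $X$ which induces multiplication by $v_n^{p^i}$ on $K(n)_*X$ and zero on $K(m)_*X$
for $m\neq n$.
\end{thm}

The proof passes to $p$-th powers several times and gives little control of $i$. The
exponent matters, because it sets the spacing of the periodic families in $\pi_*S^0$
that one obtains by iterating the self-map.

At large primes, the known examples of periodicity $1$ come from the Smith--Toda
complexes $V(n)$, which are defined by $BP_*V(n)=BP_*/(p,v_1,\dots,v_n)$. The complex
$V(n-1)$ admits a $v_n^1$-self-map when $n=1$ and $p\geq3$ (Adams \cite{Adams}), when
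$n=2$ and $p\geq5$ (L.~Smith \cite{Smith}), and when $n=3$ and $p\geq7$ (Toda
\cite{Toda}). In 2026 two preprints of OpenAI constructed $V(4)$ at $p=1009$
\cite{OAI4}, and $V(n)$ at some prime depending on $n$ \cite{OAIn}. Angeltveit
\cite{Ang} then obtained a $v_4^1$-self-map of $V(3)$ for all $p\geq11$. At a fixed
prime this sequence of examples has to stop: Nave \cite{Nave} proved that
$V(\frac{p+1}{2})$ does not exist for $p\geq7$.

At small primes it stops almost at once. At $p=2$ the least periodicity is $4$ on the
Moore spectrum $M(1)$ \cite{Adams}, and it is $32$ on $M(1,4)$ \cite{BHHM} and on
$A_1$ \cite{BEM}. At $p=3$ it is $9$ on $V(1)$ \cite{BP}. Adding cells can help.
Davis and Mahowald \cite{DM} found $v_1^1$-self-maps of $Y=M(1)\sma C\eta$, and
Behrens and Pemmaraju \cite{BP} found a $v_2^1$-self-map of the smash product of
$V(1)$ with a three-cell complex at $p=3$. Bhattacharya and Egger \cite{BE}
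constructed $2$-local spectra $Z$ with $32$ cells which admit a $v_2^1$-self-map. They
asked how small the periodicity can be for a given prime and height. The best one
could hope for is a positive answer to the following.

\begin{ques}\label{ques}
Is there, for every $p$ and every $n\geq1$, a finite spectrum of type $n$ with a
$v_n^1$-self-map?
\end{ques}

To our knowledge no example was known with $n\geq3$ at the primes $2$ and $3$, and
there was no prime at which examples were known for all $n$. We answer
Question~\ref{ques} completely, with spectra that share the homological features of
$Y$ and $Z$.

Let $I_n=(p,v_1,\dots,v_{n-1})\subset BP_*$. Let $A$ be the mod $p$ Steenrod algebra,
and let $A(n)$ be the subalgebra generated by $Sq^1,\dots,Sq^{2^n}$ if $p=2$, and by
$\beta,P^1,\dots,P^{p^{n-1}}$ if $p$ is odd. As in \cite{BE}, put
$B(n)=A(n)\modmod E(Q_n)$, where $Q_n$ is the Milnor primitive. At $p=2$ one has
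$H^*Y\cong B(1)$ and $H^*Z\cong B(2)$.

\begin{main}
For every prime $p$ and every $n\geq1$ there are a finite spectrum $X$ of type $n$ and
a map $v\colon\Sigma^{2p^n-2}X\to X$ with the following properties.
\begin{enumerate}
\item $K(n)_*v$ is multiplication by $v_n$, and $K(m)_*v=0$ for all $m\neq n$,
$0\leq m\leq\infty$.
\item $BP_*X$ is a free $BP_*/I_n$-module, and $BP_*v$ is multiplication by $v_n$.
\item As an $A(n)$-module, $H^*X$ is a direct sum of suspensions of $B(n)$.
\end{enumerate}
\end{main}

\begin{rem}
The content of (1) is that $K(n)_*v$ is a scalar. A $v_n^k$-self-map of $X$ always has
a $k$-th root on a wedge of $k$ suspensions of $X$. That root has degree $2p^n-2$, but
it permutes the summands cyclically.
\end{rem}

The proof uses nothing about $v_n$ except that it is invariant modulo $I_n$, so we
work in that generality. We regard $BP_*$ as a subring of $MU_*$ through Quillen's
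splitting.

\begin{defn}\label{defn:free}
A regular sequence $u_0,\dots,u_n$ in $BP_*$, in which $u_0\neq1$ is a power of $p$
and the other terms are homogeneous of positive degree, is \emph{invariant} if
\[ \eta_R(u_i)-\eta_L(u_i)\in(u_0,\dots,u_{i-1})\cdot BP_*BP\qquad\text{for all }i.\]
For $J=(u_0,\dots,u_{n-1})$ put
$MU/J=MU/u_0\otimes_{MU}\dots\otimes_{MU}MU/u_{n-1}$. A finite spectrum $X$ is
\emph{$J$-free} if the $MU$-module $MU\sma X$ is a nonempty finite wedge of
suspensions of $MU/J$.
\end{defn}

If $X$ is $J$-free, then $BP_*X=BP_*\otimes_{MU_*}MU_*X$ is free over $BP_*/J$. So $X$
is a generalized Moore spectrum up to multiplicity.

\begin{thm}\label{thm:invariant}
Let $u_0,\dots,u_n$ be an invariant regular sequence with $n\geq1$, and let
$J=(u_0,\dots,u_{n-1})$. There are a $J$-free finite spectrum $X$ and a map
$v\colon\Sigma^{|u_n|}X\to X$ such that $MU\sma v$ is homotopic, as a map of
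$MU$-modules, to multiplication by $u_n$. The cofiber of $v$ is $(J,u_n)$-free.
\end{thm}

Invariance is also necessary (Remark~\ref{rem:necessary}). Thus the obstructions of
Adams, Toda and Nave all disappear once a finite multiplicity is allowed.

The idea is to adjoin the self-map as a variable $x$ and then impose the equation
$x=v_n$. The element $v_n$ does not exist in $\pi_*S^0$, but it does exist in the
homotopy of a skeleton $L$ of $BP$, say with $m$ cells. Let $N$ be the cofiber of
$x-v_n$, viewed as a map from a free $S[x]$-module of rank one to $L\sma S[x]$. Modulo
$I_n$, the module $N$ has rank $m-1$ away from the locus $x=v_n$, and its rank jumps
on that locus. An idempotent of J.~Smith cuts out a summand of a tensor power of $N$
which is supported on the locus, and this leads to a finite spectrum. The difficulty
is that the tensor product of $S[x]$-modules is not symmetric, so the idempotent has
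no a priori meaning. We construct by hand the one transposition that is needed.

The idempotents are those which Smith introduced to construct type $n$ complexes
(see \cite[\S4]{HS} and \cite[Appendix~C]{Rav}), following Mitchell's use of the
Steinberg idempotent \cite{Mit}. The $\mathbb{E}_2$-structure on $S[x]$ is due to
Lurie \cite{Rot}. We do not use the Adams spectral sequence, the nilpotence theorem or
Theorem~\ref{thm:HS}. Two other recent developments are related to our problem, and
neither is used here. Burklund, Hausmann, Levy and Meier \cite{BHLM} realize
invariant elements by self-maps up to $p$-th powers, also equivariantly. Burklund,
Clausen and Levy have announced that Morava $E$-theory is the $T(n)$-local colimit of
the finite Galois extensions of the $T(n)$-local sphere (see \cite{BenM}), which bears
on Question~\ref{ques} after telescopic localization.

\begin{rem}
Our spectra are large, and at $p=n=2$ they are no substitute for $Z$ in computations.
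We do not determine the least possible multiplicity. In particular we do not decide
whether a single copy of $B(n)$ can be realized in general.
\end{rem}

\subsection*{Organization of the paper}
Section~\ref{sec:modules} collects what we need about modules over $S[x]$ and $MU[x]$.
Section~\ref{sec:smith} recalls Smith's idempotents.

In Section~\ref{sec:permute} we define $N$ and lift permutations to its tensor powers.

Theorem~\ref{thm:invariant} is proved in Section~\ref{sec:realize}, and the Main
Theorem is deduced in Section~\ref{sec:main}.

\section{Modules over $S[x]$ and $MU[x]$}\label{sec:modules}

Fix an even integer $d>0$. A module over the following ring is in particular a
spectrum with a self-map of degree $d$. The construction is Lurie's
\cite[\S3.4]{Rot}; we recall it in order to record what happens over $MU$.

\begin{prop}\label{prop:R}
There is an $\mathbb{E}_2$-ring $R=S[x]$, with underlying spectrum
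$\bigvee_{j\geq0}S^{jd}$, such that the $\mathbb{E}_2$-$MU$-algebra $U=MU\sma R$
underlies an $\mathbb{E}_\infty$-$MU$-algebra. Moreover $U_*=MU_*[x]$, where
$x\in\pi_dR$ is the inclusion of the summand $j=1$.
\end{prop}

\begin{proof}
Looping $BU(1)\to BU$ twice gives an $\mathbb{E}_2$-map
$\mathbb{Z}\to\mathbb{Z}\times BU$ which is an isomorphism on $\pi_0$. Let $R$ be the
Thom spectrum of the $\mathbb{E}_2$-map
\[ \mathbb{N}\xrightarrow{\ d/2\ }\mathbb{Z}\longrightarrow\mathbb{Z}\times BU
\longrightarrow\Pic(S),\]
whose last arrow is the $J$-homomorphism. See \cite{ACB} for multiplicative structures
on Thom spectra. Then $R=\bigvee_j S^{jd}$, and the products
$S^{id}\sma S^{jd}\to S^{(i+j)d}$ are equivalences, so $U_*=MU_*[x]$.

The canonical orientation of $MU$ is a nullhomotopy of the infinite loop map
$BU\to\Pic(MU)$. Hence $\mathbb{Z}\times BU\to\Pic(MU)$ factors, as an infinite loop
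map, through the projection to $\mathbb{Z}$. It follows that $U$ is the Thom spectrum
of an $\mathbb{E}_\infty$-map $\mathbb{N}\to\mathbb{Z}\to\Pic(MU)$.
\end{proof}

Since $R$ is an $\mathbb{E}_2$-ring, left $R$-modules form a monoidal stable
$\infty$-category, whose product $\otimes$ preserves colimits in each variable
\cite[\S4.8.5, \S5.1.4]{HA}. We do not assume any braiding. The functor
$-\sma R$ from spectra to $R$-modules is monoidal, and so is the functor $MU\sma-$
from $R$-modules to $U$-modules. For a spectrum $L$ and an $R$-module $M$ there are
natural equivalences
\begin{equation}\label{eqn:central}
(L\sma R)\otimes M\simeq L\sma M\simeq M\otimes(L\sma R).
\end{equation}
When $M=L\sma R$, their composite is the map which interchanges the two copies of $L$.

The category of $U$-modules is symmetric monoidal. For a regular sequence
$w_1,\dots,w_r$ of homogeneous elements generating a proper ideal
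$\mathfrak a\subset U_*$, we write $U/\mathfrak a=U/w_1\otimes_U\dots\otimes_UU/w_r$.
Its homotopy is $U_*/\mathfrak a$. The first part of the next lemma is standard
\cite[Chapter~V]{EKMM}.

\begin{lem}\label{lem:quotients}
\begin{enumerate}
\item Every homogeneous element of $\mathfrak a$ acts on $U/\mathfrak a$ by a null map
of $U$-modules. The same holds for quotients of $MU$.
\item A retract of a finite wedge of suspensions of modules of the form
$U/\mathfrak a$ is equivalent to the wedge of some of these summands.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) it suffices to show that $w=w_i$ acts trivially on the factor $U/w$.
Multiplication by $w$ is null on the bottom cell of $U/w$, so it factors through an
element of $\pi_{2|w|+1}(U/w)$. This group is zero, because $U_*$ is an integral
domain concentrated in even degrees. The argument for $MU$ is identical.

For (2), note that $\pi_*(U/\mathfrak a)$ is generated by $1$. So a self-map of degree
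zero is an equivalence exactly when it acts by a unit on $\pi_0(U/\mathfrak a)$, which
is a nonzero quotient of $\Zp$. Thus $U/\mathfrak a$ has a local endomorphism ring.
Idempotents split in the homotopy category of $U$-modules, and the claim is the
Krull--Schmidt theorem \cite[\S4]{Krause}.
\end{proof}

\section{Smith's idempotents}\label{sec:smith}

In this section we recall an idempotent which distinguishes rank $m$ from smaller
ranks. We only need to apply it to modules generated in even degrees, where
permutations act without signs.

\begin{lem}[J.~Smith]\label{lem:smith}
Let $m\geq1$ and $k=(p-1)\binom{m+1}{2}$. There is an idempotent
$e\in\Zp[\Sigma_k]$ with the following property. If $\Lambda$ is a nonzero commutative
$\Zp$-algebra and $\Lambda^r$ is the free module of rank $r$, then $e$ acts as zero on
$(\Lambda^r)^{\otimes k}$ if and only if $r<m$.
\end{lem}

\begin{proof}
Let $\lambda$ be the partition of $k$ with rows $\lambda_i=(p-1)(m+1-i)$ for
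$1\leq i\leq m$. Write a column index as $j=(p-1)(c-1)+t$ with $1\leq t\leq p-1$. That
column has length $m+1-c$, so the hook length of the box $(i,j)$ is
\[ (\lambda_i-j)+(m+1-c-i)+1=p(m+2-i-c)-t,\]
which is prime to $p$. The Young symmetrizer $c_\lambda$ satisfies
$c_\lambda^2=hc_\lambda$, where $h$ is the product of the hook lengths
\cite[Lecture~4]{FH}. So $e=c_\lambda/h$ is an idempotent in $\Zp[\Sigma_k]$.

The image of $e$ on $(\Zp^r)^{\otimes k}$ is a free direct summand. Its
rationalization is the Schur module $\mathbb{S}_\lambda(\mathbb{Q}^r)$, which vanishes
exactly when $r$ is less than the number of rows of $\lambda$ \cite[Theorem~6.3]{FH}.
Now extend scalars to $\Lambda$.
\end{proof}

\section{Permuting the factors of $N^{\otimes k}$}\label{sec:permute}

We now define the module $N$. We show that, although $\Sigma_k$ is not known to act on
$N^{\otimes k}$, each permutation can be lifted to it individually.

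\begin{notn}\label{notn}
Let $u\in BP_d$. Give $BP$ a cell structure with cells in even dimensions and a single
$0$-cell, and let $L$ be its $(2d+2)$-skeleton. Let $m$ be the number of cells of $L$.
Let $b\in\pi_0L$ be the bottom cell, and let $a\in\pi_dL\cong BP_d$ correspond to $u$.
Put
\[ V=L\sma R,\qquad s=b\sma x-a\sma1\in\pi_dV,\]
and define $N$ by the cofiber sequence of $R$-modules
\[ \Sigma^dR\xrightarrow{\ s\ }V\xrightarrow{\ \iota\ }N.\]
The group $\Sigma_k$ acts on $V^{\otimes k}=L^{\sma k}\sma R$ by permuting the copies
of $L$. We write $\tau$ for the transposition of $V\otimes V$.
\end{notn}

\begin{prop}\label{prop:swap}
There is a map of $R$-modules $\sigma\colon N\otimes N\to N\otimes N$ such that
$\sigma\circ(\iota\otimes\iota)\simeq(\iota\otimes\iota)\circ\tau$.
\end{prop}

\begin{proof}
The cofiber of $L\sma L\to BP\sma BP$ has cells in dimensions at least $2d+4$, and
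$\pi_*(BP\sma BP)$ is concentrated in even degrees. Therefore
\begin{equation}\label{eqn:vanish}
\pi_{2d+1}(V\otimes V)=\bigoplus_{j\geq0}\pi_{2d+1-jd}(L\sma L)=0.
\end{equation}

The module $N\otimes N$ is the total cofiber of the square obtained by tensoring
$s\colon\Sigma^dR\to V$ with itself. Identify both $\Sigma^dR\otimes V$ and
$V\otimes\Sigma^dR$ with $\Sigma^dV$, and define $N_1$ by the cofiber sequence
\begin{equation}\label{eqn:N1}
\Sigma^dV\vee\Sigma^dV\xrightarrow{(s\otimes1,\ 1\otimes s)}V\otimes V
\longrightarrow N_1\xrightarrow{\ \partial\ }\Sigma^{d+1}V\vee\Sigma^{d+1}V.
\end{equation}
Then $N\otimes N$ is the cofiber of a map $\Sigma^{2d+1}R\to N_1$. This map is an
element $\phi\in\pi_{2d+1}N_1$, and $\partial\phi=\pm(s,-s)$. No further signs occur,
because $d$ is even.

Apply the naturality of \eqref{eqn:central} to the map $s$. It gives
$\tau\circ(s\otimes1)\simeq1\otimes s$, and hence also
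$\tau\circ(1\otimes s)\simeq s\otimes1$. So there is a self-map of the cofiber
sequence \eqref{eqn:N1} which is $\tau$ on $V\otimes V$ and interchanges the two wedge
summands. Call its component on $N_1$ by the name $\sigma_1$. Then
$\partial(\sigma_1\phi)=-\partial\phi$. By \eqref{eqn:vanish}, $\partial$ is injective
on $\pi_{2d+1}N_1$, so $\sigma_1\phi=-\phi$. Therefore $\sigma_1$ extends to a self-map
$\sigma$ of the cofiber of $\phi$.
\end{proof}

\begin{cor}\label{cor:lift}
For every $k\geq1$ and every $c\in\Zp[\Sigma_k]$ there is a map of $R$-modules
$\tilde c\colon N^{\otimes k}\to N^{\otimes k}$ such that
$\tilde c\circ\iota^{\otimes k}\simeq\iota^{\otimes k}\circ c$.
\end{cor}

\begin{proof}
The elements $c$ for which some $\tilde c$ exists form a $\Zp$-subalgebra of
$\Zp[\Sigma_k]$. It contains each transposition $(i,i+1)$, for which we take
$1^{\otimes(i-1)}\otimes\sigma\otimes1^{\otimes(k-i-1)}$.
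\end{proof}

We claim no relations among the maps $\tilde c$, and none will be needed.

\section{Realization of invariant sequences}\label{sec:realize}

The goal of this section is the inductive step of Theorem~\ref{thm:invariant}.

\begin{prop}\label{prop:step}
Let $u_0,\dots,u_{n-1},u$ be an invariant regular sequence with $n\geq1$. Put
$J=(u_0,\dots,u_{n-1})$ and $d=|u|$. If there is a $J$-free finite spectrum $F$, then
there are a $J$-free finite spectrum $X$ and a map $v\colon\Sigma^dX\to X$ such that
$MU\sma v$ is multiplication by $u$ as a map of $MU$-modules.
\end{prop}

We use Notation~\ref{notn} for this $u$, and we take $k$ and $e$ from
Lemma~\ref{lem:smith} for the number $m$ of cells of $L$. Choose a lift $\tilde e$ of
$e$ as in Corollary~\ref{cor:lift}. Put
\[ y=x-u\in U_d,\qquad\Ub=U/J.\]
Since $y$ is monic in $x$, the sequence $u_0,\dots,u_{n-1},y$ is regular in $U_*$. For
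a $U$-module $M$ and an $R$-module $M'$ we abbreviate $M\otimes_U(MU\sma M')$ to
$M\otimes M'$.

The $U$-module $MU\sma V=U\sma L$ is free on $m$ generators of even degree, one of
which is $b$. The Hurewicz image of $u$ in $BP_*BP$ is $\eta_R(u)$, which is congruent
to $u\cdot1$ modulo $J$. Map this congruence to $MU_*BP$, which agrees with $MU_*L$ in
degrees at most $d$. We find that the Hurewicz image of $s$ satisfies
\begin{equation}\label{eqn:section}
s\equiv y\,b\pmod{J\cdot U_*L}.
\end{equation}
This is the only place where invariance is used.

\begin{lem}\label{lem:shape}
The $U$-module $\Ub\otimes N^{\otimes k}$ is a finite wedge of suspensions of $\Ub$
and of $\Ub/y$.
\end{lem}

\begin{proof}
For any $U$-module $M$, the module $M\otimes V$ is a wedge of $m$ suspensions of $M$.
The components of $1\otimes s\colon\Sigma^dM\to M\otimes V$ are the multiplications by
the coordinates of $s$. Suppose that $J$ acts on $M$ by null maps. By
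\eqref{eqn:section}, the component at $b$ is then multiplication by $y$, and the other
components are null. Hence
\begin{equation}\label{eqn:MN}
M\otimes N\simeq M/y\ \vee\ (\text{a wedge of $m-1$ suspensions of }M).
\end{equation}
By Lemma~\ref{lem:quotients}(1) this applies to $M=\Ub$ and to $M=\Ub/y$. In the
second case $y$ also acts by a null map, so $M/y\simeq M\vee\Sigma^{d+1}M$. The lemma
follows by tensoring with one copy of $N$ at a time.
\end{proof}

The next lemma says that $\tilde e$ vanishes away from the locus $x=u$, but not on it.

\begin{lem}\label{lem:support}
\begin{enumerate}
\item The map $\tilde e$ induces zero on $\pi_*(y^{-1}\Ub\otimes N^{\otimes k})$.
\item No power of $\tilde e$ induces zero on $\pi_*(\Ub/y\otimes N^{\otimes k})$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M$ be $y^{-1}\Ub$ or $\Ub/y$. In both cases $M_*$ is a nonzero commutative ring,
and $M\otimes N^{\otimes j}$ is a wedge of suspensions of $M$ for every $j$, by
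\eqref{eqn:MN}. Consider the map
\[ \iota_*\colon\ M_*\otimes_{U_*}(U_*L)^{\otimes k}=\pi_*(M\otimes V^{\otimes k})
\longrightarrow\pi_*(M\otimes N^{\otimes k})\]
induced by $\iota^{\otimes k}$. The group $\Sigma_k$ acts on the source by permuting
the tensor factors, and $\tilde e\,\iota_*=\iota_*e$. We factor
$1\otimes\iota^{\otimes k}$ as the composite of the maps
\begin{equation}\label{eqn:steps}
(M\otimes N^{\otimes j})\otimes V\otimes V^{\otimes(k-j-1)}\longrightarrow
(M\otimes N^{\otimes j})\otimes N\otimes V^{\otimes(k-j-1)},\qquad0\leq j<k.
\end{equation}

Let $M=y^{-1}\Ub$. Then $1\otimes s$ is a split monomorphism, so
$M\otimes V\to M\otimes N$ is a split epimorphism. Therefore so is each map
\eqref{eqn:steps}, and $\iota_*$ is surjective. As $\iota s=0$, the map $\iota_*$ kills
every elementary tensor with a factor $s$. By \eqref{eqn:section} and the invertibility
of $y$, it kills every elementary tensor with a factor $b$. These tensors span the
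kernel of the $\Sigma_k$-equivariant projection
\[ M_*\otimes_{U_*}(U_*L)^{\otimes k}\longrightarrow
M_*\otimes_{U_*}(U_*L/U_*b)^{\otimes k}.\]
The module $U_*L/U_*b$ is free of rank $m-1$, so $e$ is zero on the target by
Lemma~\ref{lem:smith}. Hence $\iota_*e=0$. Since $\iota_*$ is surjective, $\tilde e$
induces zero.

Let $M=\Ub/y$. Then $1\otimes s$ is null, so $M\otimes V\to M\otimes N$ is a split
monomorphism. Therefore so is each map \eqref{eqn:steps}, and $\iota_*$ is injective.
As $U_*L$ has rank $m$, the idempotent $e$ is nonzero on the source by
Lemma~\ref{lem:smith}. So $\tilde e^{\,r}\iota_*=\iota_*e\neq0$ for all $r\geq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $T=F\sma N^{\otimes k}$. This $R$-module is built from finitely many suspensions of
$R$. The finite spectrum $F$ is rationally trivial and $d>0$, so each homotopy group of
$F\sma R$, and hence of $T$, is finite. It follows that there are only finitely many
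homotopy classes of $R$-module maps $T\to T$. Some positive power $\epsilon$ of
$1_F\sma\tilde e$ is therefore idempotent. Let $X$ be the corresponding retract of the
$R$-module $T$, and let
\[ v\colon\Sigma^dX\to X\]
be the map of spectra given by multiplication by $x$.

Because $F$ is $J$-free, the $U$-module
\[ MU\sma T\simeq(U\sma F)\otimes N^{\otimes k}\]
is a nonempty finite wedge of suspensions of $\Ub\otimes N^{\otimes k}$. On each of
them $\epsilon$ acts as the same power of $\tilde e$. By Lemma~\ref{lem:shape} and
Lemma~\ref{lem:quotients}(2), the retract $MU\sma X$ is a finite wedge of suspensions
of $\Ub$ and $\Ub/y$. By Lemma~\ref{lem:support}(1) we have $y^{-1}(MU\sma X)=0$, so
$\Ub$ does not occur. By Lemma~\ref{lem:support}(2) we have
$U/y\otimes_U(MU\sma X)\neq0$, so the wedge is nonempty.

Thus $MU\sma X$ is a nonempty finite wedge of suspensions of $\Ub/y$. The map of
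$MU$-modules $MU/J\to\Ub/y$ is an isomorphism on homotopy groups, hence an equivalence.
By Lemma~\ref{lem:quotients}(1), $y=x-u$ acts on $MU\sma X$ by a null map. So
$MU\sma v$ is multiplication by $u$.

It remains to see that $X$ is a finite spectrum. It is bounded below, being a retract
of $T$. Since $MU\sma X$ is a finite $MU$-module, the total homology
\[ H_*(X;\Zp)=\pi_*\bigl(H\Zp\otimes_{MU}(MU\sma X)\bigr)\]
is finitely generated over $\Zp$. A bounded below $p$-local spectrum with this property
is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
We use induction on $n$. The Moore spectrum $S^0/u_0$ is $(u_0)$-free. Given a $J$-free
spectrum, Proposition~\ref{prop:step} with $u=u_n$ provides $X$ and $v$. If $Cv$ is the
cofiber of $v$, then $MU\sma Cv$ is the cofiber of multiplication by $u_n$ on a wedge
of suspensions of $MU/J$. So $Cv$ is $(J,u_n)$-free, and the induction continues.
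\end{proof}

\begin{rem}\label{rem:necessary}
Invariance cannot be dropped. Let $J$ be an invariant ideal, and suppose that $BP_*X$
is nonzero and free over $BP_*/J$. If a self-map of $X$ induces multiplication by $u$,
then this multiplication commutes with the coaction $\psi$. So $\eta_L(u)-\eta_R(u)$
annihilates the image of $\psi$. That image generates $BP_*BP\otimes_{BP_*}BP_*X$,
which is a nonzero free module over $BP_*BP/J$. Hence $u$ is invariant modulo $J$.
\end{rem}

\section{Existence of a $v_n^1$-self-map}\label{sec:main}

We apply Theorem~\ref{thm:invariant} to the sequence $p,v_1,\dots,v_n$, which is
invariant because $\eta_R(v_i)\equiv v_i$ modulo $I_i$. To obtain part (3) of the Main
Theorem we need one more complex, which comes from Smith's original argument. Let
\[ \mathcal P=A(n)\modmod E(Q_0,\dots,Q_n).\]
Recall from \cite{BM} that
\[ H^*BP=A\modmod E(Q_0,Q_1,\dots),\qquad H^*(BP/I_n)=A\modmod E(Q_n,Q_{n+1},\dots).\]
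These are quotient Hopf algebras of $A$, and the images of $A(n)$ in them are
$\mathcal P$ and $B(n)$ respectively. A connected Hopf algebra is free over any Hopf
subalgebra \cite{MM}. So $H^*BP$ is free over $\mathcal P$, and $H^*(BP/I_n)$ is free
over $B(n)$.

\begin{lem}\label{lem:W}
There is a nonzero finite spectrum $W$, with cells in even dimensions only, such that
$H^*W$ is a free $\mathcal P$-module.
\end{lem}

\begin{proof}
Let $L'$ be a skeleton of $BP$ whose dimension is at least the top degree of
$\mathcal P$. The bottom class of $H^*L'$ generates a free $\mathcal P$-module. It
splits off because $\mathcal P$ is self-injective, say $H^*L'=\mathcal P\oplus C$. Take
$k$ and $e$ from Lemma~\ref{lem:smith} with $m=\dim H^*L'$, and let $W$ be the retract
of $(L')^{\sma k}$ defined by $e$. Its integral homology is nonzero, torsion free and
even.

As a module over both $\mathcal P$ and $\Sigma_k$, the cohomology
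$(H^*L')^{\otimes k}$ is the direct sum of $C^{\otimes k}$ and of the terms with at
least one factor $\mathcal P$. The second summand is $\mathcal P$-free. The idempotent
vanishes on the dual of $C^{\otimes k}$, and hence on $C^{\otimes k}$, because
$\dim C<m$. So $H^*W$ is a summand of a free $\mathcal P$-module, and is therefore
free.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Theorem~\ref{thm:invariant} gives an $I_n$-free spectrum $X'$ and a self-map $v'$ of
degree $2p^n-2$ such that $MU\sma v'$ is multiplication by $v_n$. Put
\[ X=W\sma X',\qquad v=1_W\sma v'.\]
Since $MU\sma W$ is a nonzero finite free $MU$-module, $X$ is again $I_n$-free and
$MU\sma v$ is multiplication by $v_n$. This gives (2).

The spectra $BP$ and $K(m)$ can be constructed as $MU$-modules
\cite[Chapter~V]{EKMM}. One obtains $K(m)$ from $BP$ by killing every $v_i$ with
$i\neq m$, where $v_0=p$, and inverting $v_m$ if $m<\infty$. Then
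\[ K(m)\sma X\simeq K(m)\otimes_{MU}(MU\sma X)\]
is a nonempty wedge of suspensions of $K(m)\otimes_{MU}MU/I_n$. This module is zero for
$m<n$, and it is a wedge of $2^n$ suspensions of $K(n)$ for $m=n$. So $X$ has type $n$.
The map $K(m)\sma v$ is multiplication by $v_n\in MU_*$, which we may let act on the
factor $K(m)$. For $m\neq n$ that module has $MU/v_n$ as a tensor factor, so the map is
null by Lemma~\ref{lem:quotients}(1). This gives (1).

Finally, $H^*X=H^*W\otimes H^*X'$ is a direct sum of suspensions of the $A(n)$-module
$\mathcal P\otimes H^*X'$. This module is a direct summand of
$H^*BP\otimes H^*X'=H^*(BP\sma X')$. As $BP\sma X'$ is a wedge of suspensions of
$BP/I_n$, its cohomology is a free $B(n)$-module. A direct summand of a free module
over the finite local algebra $B(n)$ is free. This gives (3).
\end{proof}

\begin{rem}
If $F$ is any finite spectrum of type at most $n$, then $F\sma X$ has type $n$, and
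$1_F\sma v$ is a $v_n^1$-self-map of it. In particular, every type $n$ spectrum
acquires periodicity $1$ after smashing with one fixed complex of type $n$.
\end{rem}

\end{document}
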